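\documentclass[10pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathcal T}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Lim}{Lim}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{examp}{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Optimal transport and the Penrose inequality]{Optimal transport and the
Penrose inequality under the strong energy condition}
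\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lorentzian optimal transport is used to compare the area of a black hole with its
mass. Consider a globally hyperbolic spacetime of dimension at least four with
nonnegative timelike Ricci curvature and an end which is asymptotically flat, or
conical, at late times. It is shown that the mass of the end is nonnegative and
bounds the area of every section of the event horizon, with the sharp Schwarzschild
constant. No symmetry, no dominant energy condition and no information on the final
state near the black hole are assumed.
\end{abstract}

\maketitle

\section{Introduction}

Optimal transport was carried over to spacetimes in the hope that it would do for
general relativity what it has done for Riemannian geometry. The existence and
intermediate regularity of optimal couplings were established by Suhr \cite{suhr},
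who names fluid dynamics and curvature as the intended applications. McCann
\cite{mccann} and Mondino--Suhr \cite{ms} then showed that displacement convexity of
the entropy characterizes the strong energy condition. Singularity theorems
\cite{cm}, splitting theorems \cite{bgmos} and Hawking's area theorem
\cite{ketterer,cmm} have since been obtained from this point of view. The present
article shows that the theory also detects the mass of a spacetime, and that it
yields the sharp relation between mass and horizon area.

This relation goes back to Penrose \cite{penrose}. He assumed cosmic censorship and
that the exterior of a black hole settles down to a Kerr solution. Since the area
$A$ of the event horizon increases, it is then at most $16\pi m^2$, where $m$ is the
final mass. The settling down is a wide open problem. In the presence of matter, or
in higher dimensions, the possible final states are not even classified.

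Most rigorous work concerns the corresponding inequality for initial data under the
dominant energy condition. The time symmetric case is due to Huisken--Ilmanen
\cite{hi} and Bray \cite{bray}, see \cite{braylee} for dimensions below eight. A
proof for general asymptotically flat data has recently been announced in
\cite{openai}. It bounds the least area needed to enclose a trapped surface.
Ellithy \cite{ellithy} gives a spacetime proof in dimension four, again under the
dominant energy condition, with a late time hypothesis on the whole exterior of an
apparent horizon. All these arguments rest on scalar curvature.

Much less is known under a lower bound on Ricci curvature, which is the hypothesis
of the singularity theorems and of the area theorem. Positivity of mass was related
to the focusing of light in \cite{psw}. The sharp area bound is known for static
spacetimes with harmonic lapse \cite{amo}, and \cite{bf} contains a related
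isoperimetric inequality. Yang, Li and Cai \cite{ylc} prove the bound under the null
energy condition for static spherically symmetric spacetimes, and ask how far the
energy conditions of the initial data approach can be avoided in general.

Theorem \ref{main} gives the sharp bound under the strong energy condition in every
dimension, for dynamical spacetimes without symmetry. The late time behaviour is
restricted only far away from the black hole. The energy density may be negative,
and the end may be a cone over any closed connected manifold. In this generality
there is no inequality for initial data to which the theorem could be reduced, not
even in vacuum. Section \ref{results} gives the statement and the idea of the proof.
Section \ref{proofs} contains the details.

\section{The results}\label{results}

Let $(M,g)$ be a smooth globally hyperbolic spacetime of dimension $n+1\ge4$ and
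signature $(-,+,\dots,+)$. For causal $V$ set $|V|:=\sqrt{-g(V,V)}$. The {\it strong
energy condition} says that $\Ric(V,V)\ge0$ for all causal $V$.

Let $(N,g_N)$ be a closed connected Riemannian manifold of dimension $n-1$, with
volume measure $d\omega$ and total volume $|N|$. An {\it end} of $M$ is a closed
subset, which is a submanifold with boundary, together with a diffeomorphism
$(t,r,\omega)$ onto $\R\times[r_0,\infty)\times N$ such that $\partial_t$ is future
timelike. On an end consider
$$g_0:=-dt^2+dr^2+r^2g_N$$
with its connection $\nabla^0$. Tensors are measured with $g_0+2dt^2$. For a
function $f$ on the end set
$$\Lim f:=\limsup_{\rho\to\infty}\ \limsup_{t\to\infty}\
\sup\{f(t,r,\omega)\,|\;\rho\le r\le2\rho,\ \omega\in N\}.$$

\begin{definition}\label{defend}
The end is {\it asymptotically conical with mass $m\in\R$} if
$$\Lim\big(|g-g_0|+r^{n/2}|\nabla^0g|+r^2|\nabla^0\nabla^0g|\big)=0
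\quad\text{and}\quad
\Lim\ r^{n-1}dr(\nabla_{\partial_t}\partial_t)=(n-2)m.$$
If $N$ is the unit sphere the end is {\it asymptotically flat}.
\end{definition}

Thus $m$ is read off from the acceleration of distant observers at rest. The limit
in $t$ is taken first, so radiation which escapes to infinity is allowed and is not
counted. The existence of such an end in a globally hyperbolic spacetime expresses
cosmic censorship for a system which remains isolated.

Set $\T_\rho:=\{r=\rho\}$ and $\Omega_\rho:=M\setminus\{r>\rho\}$. The set
$I^-(\T_\rho)$ is the same for all large $\rho$. Its complement $\mathcal B$ is the
{\it black hole} and $\partial\mathcal B$ is the {\it event horizon}. For a smooth
spacelike Cauchy hypersurface $\Sigma$ let $A(\Sigma)\in[0,\infty]$ be the perimeter
of $\mathcal B\cap\Sigma$ in $\Sigma$. It is the usual area of the boundary if
$\mathcal B\cap\Sigma$ is a Lipschitz domain.

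\begin{theorem}\label{main}
Let $(M,g)$ satisfy the strong energy condition and have an asymptotically conical
end with mass $m$. Then $m\ge0$, and every smooth spacelike Cauchy hypersurface
$\Sigma$ satisfies
$$A(\Sigma)\le|N|\,(2m)^{\frac{n-1}{n-2}}.$$
\end{theorem}

For an asymptotically flat end and $n=3$ this is $A(\Sigma)\le16\pi m^2$. The
horizon may have any topology and any number of components.

\begin{examp}
Let $\Ric_{g_N}\ge(n-2)g_N$ and $m>0$. The Kruskal extension of
$$g_m:=-(1-2mr^{2-n})\,dt^2+(1-2mr^{2-n})^{-1}dr^2+r^2g_N$$
has Ricci tensor $\Ric_{g_N}-(n-2)g_N\ge0$. Its ends have mass $m$ and its horizon
is $\{r^{n-2}=2m\}$. So equality occurs in Theorem \ref{main} for every such $N$.
\end{examp}

\begin{cor}\label{coradm}
Let $(M,g)$ satisfy the strong energy condition and have an end over the unit sphere
on which $|(\nabla^0)^i(g-g_m)|=o(r^{2-n-i})$ for $i\le2$, uniformly in $t\ge0$.
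Then the ADM mass of the slices $\{t=\mathrm{const}\ge0\}$ satisfies
$$m_{\rm ADM}\ge\frac12\Big(\frac{A(\Sigma)}{|S^{n-1}|}\Big)^{\frac{n-2}{n-1}}.$$
\end{cor}

Indeed both masses equal $m$. The corollary applies in particular to stationary and
to time periodic black holes with these asymptotics.

\begin{remark}
LeBrun's scalar flat manifolds \cite{lebrun} are complete vacuum initial data of
negative mass, with $N$ a lens space. So Theorem \ref{main} is a statement about the
evolution and not about a single slice. It shows that a globally hyperbolic
development of such data cannot keep its far field for all time.
\end{remark}

\begin{remark}
In a radiating spacetime $m$ is expected to be the final Bondi mass. This
identification is neither proved nor used here. Whether the null energy condition
suffices in Theorem \ref{main} is left open.
\end{remark}

The idea of the proof is as follows. Fill a long causal diamond, cut off by a
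distant wall, with a fluid of density one. Displace the fluid slightly by the volume
preserving coupling which maximizes the logarithm of the time separation. Let $u$ be
the potential and $V$ the velocity of this transport, and set $S:=|V|^2\Hess u$. The
remainder term in displacement convexity bounds $\int|S|^2$ from above by the mass.
On the other hand $u$ is infinite on the null boundary of the diamond. This forces
$S$ to have a definite integral along every light ray from that boundary to the far
region. A large horizon provides many such rays, and a length-area argument bounds
$\int|S|^2$ from below. Outgoing rays detect the smallest eigenvalue of $S$ and
ingoing rays the largest one. Using both gives the sharp constant.

\section{The proofs}\label{proofs}

\subsection{Normalization}

If $m\ge0$ one can assume $A(\Sigma)>0$. Fix $a>0$ with $|N|a^{n-1}<A(\Sigma)$. The
goal is $a^{n-2}\le2m$. If $m<0$ the goal is a contradiction, and Section
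\ref{rays} is not needed.

Set $d:=4+2\diam N$. The following parameters are chosen in this order: $\e>0$
small, with $\e<|m|$ if $m<0$; $L\ge10d/\e$; $\Lambda$ large; $R$ large; $T$ a large
multiple of $L$; $h>0$ small; $\delta>0$ small. Positive constants $c,C$ depend only
on $n,N,m,a$. Constants $c_*,C_*$ may also depend on $\e,L,\Lambda$. The symbol $o$
refers to $R\to\infty$ with $\e,L,\Lambda$ fixed. The constants implied by the
symbol $O$ may depend on everything except $h$ and $\delta$.

Set $\kappa:=R^{2-n}$. Replace $g$ by $R^{-2}g$ and $(t,r)$ by $(t/R-t_*,r/R)$,
where $t_*$ is large depending on $R$. Then $\mathcal B\subset\Omega_{1/2}$, and the
{\it shell} $\{\e^2/2\le r\le2\Lambda,\ t\ge-10d\Lambda\}$ lies in $I^+(\Sigma)$.
On the shell
\begin{equation}\label{shell}
\begin{gathered}
\|g-g_0\|_{C^2}=o(1),\qquad|\nabla^0g|=o(\kappa^{1/2}),\\
dr(\nabla_{\partial_t}\partial_t)\le(n-2)(m+o(1))\kappa r^{1-n}.
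\end{gathered}
\end{equation}
If $x,y$ have radii in $[\e^2/2,\rho]$, where $1\le\rho\le2\Lambda$, then
\begin{equation}\label{travel}
t(y)\ge\max\{t(x),-10d\Lambda\}+d\rho\quad\Longrightarrow\quad
y\in I^+(x)\text{ and }x\notin J^+(y),
\end{equation}
and the connecting curve can be taken in $\Omega_\rho$. Fix $\omega_0\in N$, set
$p_t:=(t,2,\omega_0)$ and
$$W:=J^+(p_{-2d\Lambda})\cap J^-(p_{T+2d\Lambda}).$$
This set is compact and causally convex, and its boundary has measure zero. By
\eqref{travel} its interior contains the points of the shell with $0\le t\le T$, and
$-4d\Lambda\le t\le T+4d\Lambda$ on $W\cap\{\e^2/2\le r\le2\Lambda\}$.

\subsection{Light rays}\label{rays}

This section uses only $\Ric\ge0$ on null vectors. Let $\rho\in[\e^2,2]$. A {\it
cut} is a $3$-Lipschitz function $\sigma\colon N\to[-4d,\infty)$. Its graph is
considered as a subset of $\T_\rho$. Let $P^-_\sigma$ be the set of points from
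which a future directed causal curve in $\Omega_\rho$ leads to
$\{t\le\sigma\}\subset\T_\rho$. Define $P^+_\sigma$ in the same way with past
directed curves and $\{t\ge\sigma\}$. Both sets are closed by the limit curve
theorem. Arguments which are the same for both signs are given for $P^-_\sigma$.

The usual deformation of a causal curve into a timelike one is available inside
$\Omega_\rho$. One moves the point with parameter $\lambda$ along a timelike vector
field tangent to $\T_\rho$, by a small amount $f(\lambda)$ with $f'/|f|$ large. In
particular the end point can be moved to the past if the initial point is.

\begin{lemma}\label{generator}
Let $P=P^\pm_\sigma$. Every $y\in\partial P\cap\inte\Omega_\rho$ is joined to the
graph of $\sigma$ by a null geodesic in $\partial P$, called a generator, which
meets $\T_\rho$ only at its end and does so transversally. If $\sigma$ is
differentiable at $\omega$, then at most one maximal generator ends over $\omega$,
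and it is normal to the graph.
\end{lemma}

\begin{proof}
Take a causal curve from $y$ as in the definition, and let $z$ be its first point on
$\T_\rho$. Up to $z$ it is a null geodesic in $\partial P$, and $t(z)\ge\sigma$,
since otherwise $y\in\inte P$. For both signs $z$ lies in the shell, by
\eqref{travel}. There $\Hess r$ is positive on null vectors tangent to $\T_\rho$, so
the geodesic is transversal.

Suppose $t(z)>\sigma$. Then the curve continues in $\Omega_\rho$ whereas the
geodesic does not. Take $z''$ shortly before $z$, and $z'$ after $z$ and much closer
to it. The short geodesic from any point near $z''$ to $z'$ is timelike and $r$
increases along it. Hence $z''\in\inte P$, a contradiction.

Finally the light cone of a point of the generator near $z$ meets $\T_\rho$ in a
smooth graph which touches $\sigma$ from above. This gives normality. Only one
future null normal direction of the graph leaves $\Omega_\rho$.
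\end{proof}

An {\it outgoing bundle} is a smooth family of disjoint future directed null
geodesic segments in $\Omega_\rho$, called {\it rays}, with the following
properties.
\begin{itemize}
\item[(a)] The rays generate the level sets of a smooth function with nonzero null
gradient. They start outside $J^+(p_{-6d\Lambda})$.
\item[(b)] They end transversally on $\T_\rho$ and are indexed by their end points
$(t,\omega)$, which fill an open set. The affine parameter $\lambda$ is normalized
by $g(\dot\gamma,\partial_t)=-1$ at the end.
\item[(c)] Writing $d\vol=J\,d\lambda\,dt\,d\omega$, one has $J\ge(a/R)^{n-1}$ at
the start.
\end{itemize}
{\it Ingoing bundles} are defined by time reversal, with $J^-(p_{T+6d\Lambda})$ in
(a). By the normalization $J\,d\omega$ is the area element of the level sets. So
$J^{1/(n-1)}$ is concave along each ray by the Raychaudhuri equation.

\begin{lemma}\label{disc}
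If $t_*$ is large, the following holds for all $\rho\in[3/2,2]$, all cuts $\sigma$
and $P=P^\pm_\sigma$. There is an arbitrarily small spacelike or null hypersurface
$Y$ with coordinates $(y',\alpha)\in\R^{n-1}\times\R$ such that
\begin{itemize}
\item[(i)] $P\cap\{\alpha\ge0\}$ consists of the origin $y$;
\item[(ii)] the discs $\{\alpha=\mathrm{const}\}$ are spacelike, and one family of
their normal null geodesics is a bundle, which is transversal to $Y$ and contains a
generator from $y$.
\end{itemize}
The bundle is outgoing for $P^-_\sigma$ and ingoing for $P^+_\sigma$.
\end{lemma}

\begin{proof}
(1) Let $Y$ be a smooth hypersurface in $\inte\Omega_\rho$ with coordinates
$(y',y^n)$, and let $y$ be a boundary point of $P\cap Y$ in $Y$. Assume
$g(\partial_n,\dot\gamma)<0$ for all generators $\gamma$ from $y$, oriented towards
$\T_\rho$. Then near $y$ the set $P\cap Y$ is the subgraph of a semiconvex function
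of $y'$. Indeed limits of generators are generators, so the assumption persists at
nearby boundary points. At each of them the light cone of a point at a fixed small
distance along a generator bounds a smooth subgraph contained in $P$, with uniform
$C^2$ bounds. This is the usual semiconvexity of horizons, cf.\ \cite{cdgh}.

(2) One finds a measurable set $Z\subset\partial P$, contained in countably many
such graphs, of area greater than $|N|(a/R)^{n-1}$, which meets every generator at
most once.

Let first $P=P^-_\sigma$. Along any sequence of radii $\rho$ and cuts with
$\min\sigma\to\infty$, the indicator functions of $P^-_\sigma$ converge pointwise on
$\Sigma\cap\inte\Omega_1$ to that of $M\setminus\mathcal B$. The perimeter is lower
semicontinuous. So for $t_*$ large every $P^-_\sigma\cap\Sigma$ has perimeter
greater than $|N|(a/R)^{n-1}$ in $\Sigma\cap\inte\Omega_1$. The cones from (1) give
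a locally uniform interior ball condition, hence the perimeter is locally finite.
Let $Z$ be the reduced boundary. Its area is the perimeter \cite[Chapter 5]{eg}. At
its points the interior normal, and therefore the generator, is unique. Thus (1)
applies with $Y\subset\Sigma$.

Let now $P=P^+_\sigma$. Take a constant cut $t'>\max\{\max\sigma,T+7d\Lambda\}$. Let
$N'\subset N$ be the compact set over which those generators of $P^-_{t'}$ end which
start on $\Sigma$. They avoid $J^-(p_{T+6d\Lambda})$ by \eqref{travel}. Each of them
starts outside $P$ and enters $P$ at an inner point $y(\omega)$ of the segment. Set
$Z:=\{y(\omega)\,|\;\omega\in N'\}$.

These segments are normal to the cut $t'$ and have no inner focal points. So near
$y(\omega)$ the normal geodesics of the cut form a smooth null hypersurface $Y$. No
generator of $P$ is tangent to $Y$ at $y(\omega)$, because towards the past it
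reaches $\T_\rho$ before $\Sigma$. Hence (1) applies with $\partial_n$ null. For the
same reason two points of $Z$ cannot lie on one generator of $P$, as the earlier one
would belong to $\inte P^-_{t'}$. The expansion of the segments is positive at the
cut by \eqref{shell}, hence everywhere by the Raychaudhuri equation. So the area of
$Z$ is at least that of $\partial P^-_{t'}\cap\Sigma\cap\inte\Omega_1$, which has
just been estimated.

(3) By Alexandrov's theorem the graphs are twice differentiable at almost every
point of $Z$. At such a point the generator is unique and normal to the graph. The
map $Z\to N$ to its end point is differentiable there, with derivative determined by
the $2$-jet of the graph. By Lemma \ref{generator} almost every $\omega$ has at most
one preimage. The area formula yields such a point $y$ at which the Jacobian is less
than $(R/a)^{n-1}$.

Center the coordinates at $y$. Let $f$ be the second order Taylor polynomial of the
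graph and set $\alpha:=y^n-f(y')-\vartheta|y'|^2$ with $\vartheta>0$. Then (i) holds
near $y$. The disc $\{\alpha=0\}$ has no focal point before the end of the
generator, since otherwise one of its points would lie in $\inte P$. This is true
for every $\vartheta>0$, and the index form is strictly monotone in $\vartheta$. So
the end point is not focal either. For small $\vartheta$ the Jacobian is still less
than $(R/a)^{n-1}$. Shrinking $Y$ gives (ii).
\end{proof}

For $1\le i\le T/L$ set $I_i:=[(i-1)L,iL]$ and
$$\mathcal S^-_i:=\Omega_2\cap J^-(p_{iL})\setminus J^-(p_{(i-1)L}),\qquad
\mathcal S^+_i:=\Omega_2\cap J^+(p_{(i-1)L})\setminus J^+(p_{iL}).$$
For each sign these slabs are pairwise disjoint. The next lemma sweeps a slab with
bundles by lowering a cut in small steps. The procedure is in the spirit of the
Oliker--Prussner and auction algorithms.

\begin{lemma}\label{sweep}
Let $\rho\in[3/2,2]$, and let $F\colon\Omega_2\to[0,\infty]$ and
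$b\colon I_i\times N\to[0,1]$ be Borel. Assume $\int FJ\,d\lambda\ge b(t,\omega)$
for almost every ray with $t\in I_i$ of every outgoing bundle. Then
$$\int_{\mathcal S^-_i}F\,d\vol\ge\int b\,dt\,d\omega-C.$$
The same holds for ingoing bundles and $\mathcal S^+_i$.
\end{lemma}

\begin{proof}
Set $t_0:=(i-1)L+3d$ and $t_1:=iL-3d$. Consider the cuts with $t_0\le\sigma\le t_1$
and
$$\int_{P^-_{t_1}\setminus P^-_\sigma}F\,d\vol\ge
\int_{\{\sigma<t\le t_1\}}b\,dt\,d\omega.$$
This family contains $t_1$ and is closed under decreasing limits. By Zorn's lemma it
has a minimal element $\sigma$. By \eqref{travel} one has
$P^-_{t_1}\setminus P^-_\sigma\subset\mathcal S^-_i$. Since $\sigma$ is
$3$-Lipschitz it suffices to show $\min\sigma=t_0$.

Suppose not, and apply Lemma \ref{disc}. Let $U$ be the union of the rays from a
small box $\{|y'|,|\alpha|\le\alpha_0\}\subset Y$. Extend $\alpha$ to $U$ as a
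constant along rays. Its gradient is null and it does not decrease along future
directed causal curves in $U$. For small $\alpha_1>0$ set
$U':=U\cap P^-_\sigma\cap\{\alpha>-\alpha_1\}$. A ray which meets $P^-_\sigma$
starts in $P^-_\sigma$. So by (i) the set $U'$ stays away from the rays through the
boundary of the box, and it shrinks to the generator as $\alpha_1\to0$.

A future directed causal curve from $U\setminus Y$ cannot return to $Y$, by strong
causality and transversality. Hence such a curve which starts in $U'\setminus Y$ and
runs in $P^-_\sigma$ never leaves $U'$. Removing $U'$ from $\{t\le\sigma\}$
therefore leaves a set $\{t\le\sigma'\}$, and $U'\setminus Y$ is disjoint from
$P^-_{\sigma'}$. Locally $\sigma'$ is $\sigma$ or the minimum of $\sigma$ and a
function with spacelike graph. So it is a cut, $\sigma'\ne\sigma$, and
$\sigma'\ge t_0$ for small $\alpha_1$. The rays which end in
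$\{\sigma'<t\le\sigma\}$ lie in $U'$. Consequently
$$\int_{P^-_\sigma\setminus P^-_{\sigma'}}F\,d\vol\ge
\int_{\{\sigma'<t\le\sigma\}}b\,dt\,d\omega,$$
contrary to minimality.
\end{proof}

The following estimate of extremal length is the only form in which the area of the
horizon will be used.

\begin{prop}\label{modulus}
Let $\rho\in[3/2,2]$ and let $E\subset I_i\times N$ be a Borel set of measure at
least $(1-\e)L|N|$. Let $f_1,f_2\ge0$ be Borel functions vanishing outside $W$.
Assume
$$\Big(\int f_1\,d\lambda\Big)^2+\int f_2\,d\lambda\ge1$$
for almost every ray ending in $E$ of every outgoing bundle. Then
$$\int_{\mathcal S^-_i}(f_1^2+CRf_2)\,d\vol\ge(1-C\e)(n-2)\kappa a^{n-2}L|N|.$$
The same holds for ingoing bundles and $\mathcal S^+_i$.
\end{prop}

\begin{proof}
Follow a ray $\gamma$ backwards from its end in $E$ and set $j:=J^{1/(n-1)}$. In the
shell $\gamma$ is $C^1$-close to a null geodesic of $g_0$, along which $(r^2)''=2$.
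Since $\gamma$ stays in $\Omega_\rho$ and satisfies (a), it reaches $\T_{\e^2}$
within affine length $\rho+\e$. In particular it is almost radial at its end, where
$j\ge(1-\e)\rho$. By concavity $j\ge a/R$ along the whole ray.

If $\gamma$ continues in $\Omega_{\e^2}$ for a further length $\e$, concavity gives
\begin{equation}\label{long}
\int_{\gamma\cap\Omega_{\e^2}}J\,d\lambda\ge c\,\e^n.
\end{equation}
Otherwise it reaches its start or leaves $\Omega_{\e^2}$ within this length. It
cannot leave at a point of $W$, since it would then cross the shell and leave
$\Omega_\rho$. So $\gamma\cap W$ lies in a final segment of length at most
$\rho+2\e$. On this segment $j$ dominates the affine function with boundary values
$a/R$ and $(1-\e)\rho$. Integration gives
\begin{equation}\label{short}
\int_{\gamma\cap W}\frac{d\lambda}J\le\frac1K,\qquad
K:=(1-C\e)(n-2)\kappa a^{n-2}.
\end{equation}
In both cases the function
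$$F:=K^{-1}f_1^2+(R/a)^{n-1}f_2+C\e^{-n}\mathbf 1_{\Omega_{\e^2}}$$
satisfies $\int FJ\,d\lambda\ge1$, by \eqref{long} or by \eqref{short} and the
Cauchy--Schwarz inequality. Lemma \ref{sweep} with $b=\mathbf 1_E$ now yields the
claim, provided
$$\vol(\mathcal S^-_i\cap\Omega_{\e^2})\le C\e^{2n}L.$$

To see this consider the constant cuts of $\T_{\e^2}$. For
$x\in\mathcal S^-_i\cap\inte\Omega_{\e^2}$ the least $t$ with $x\in P^-_t$ is within
$2d$ of $I_i$. One has $x\in\partial P^-_t$, since otherwise the end point could be
moved to the past. So $x$ lies on a normal null geodesic of the cut, with no focal
point in between. The expansion at the cut is $(1+o(1))(n-1)\e^{-2}$. Hence this
segment has length at most $2\e^2$ and area element at most
$2\e^{2(n-1)}d\omega$. The area formula gives the bound.
\end{proof}

\subsection{A confining weight}

A conformal change now cancels the attraction of the mass outside $\Omega_3$. This
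converts the mass into negative Ricci curvature. If $m\ge0$ let $\beta(r)$ be smooth
and nondecreasing with $\beta=0$ for $r\le2$ and $\beta=m+\e$ for $r\ge3$. If $m<0$
let $\beta=0$. Define $w=w(r)$ by $w=0$ on $\Omega_2$ and
$w'=-(n-2)\kappa\beta r^{1-n}$. {\it From now on $g$ is replaced by $e^{2w}g$.}
Neither the causal structure nor the geometry of $\Omega_2$ changes, so Section
\ref{rays} remains valid.

Write a future causal vector on the shell as $V=V^t\partial_t+V^x$ with $dt(V^x)=0$,
and let $\|V^x\|$ be the $g_0$-norm. Then
\begin{align}
\Hess r(V,V)&\ge\frac{\|V^x\|^2-dr(V)^2}r
+\frac{(n-2)\kappa}{r^{n-1}}\Big(\beta-m-\frac\e2\Big)(V^t)^2-o(1)\|V^x\|^2,
\label{hessr}\\
\Ric(V,V)&\ge-\Big(\frac{(n-2)\kappa}{r^{n-1}}\beta'+o(\kappa)\Big)(V^t)^2
-o(1)\|V^x\|^2,\label{ric}
\end{align}
and $\Ric(V,V)\ge0$ on $\Omega_2$. For $\beta=0$ the first inequality follows from
\eqref{shell}, the mixed terms being $o(\kappa^{1/2})V^t\|V^x\|$. In terms of the
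old metric the conformal change adds $-dw\otimes dr-dr\otimes dw+g(\nabla w,\nabla
r)g$ to $\Hess r$. To $\Ric$ it adds
$$-(n-1)(\Hess w-dw\otimes dw)-\big(\tr_g\Hess w+(n-1)g(\nabla w,\nabla w)\big)g,$$
where $\tr_g\Hess w=-(n-2)\kappa\beta'r^{1-n}+o(\kappa)$. This gives both
inequalities.

Let $\theta(x)=0$ for $x\le1$ and $\theta'(x)=e^{-1/(x-1)}$ for $x>1$. Set
$$\Theta:=\frac\theta{\theta(\Lambda)},\qquad
k(t):=\frac{\theta(2-t)+\theta(t+2-T)}{20d\Lambda},\qquad
\chi:=1-\Theta(r+k(t)).$$
One has $0\le k\le1/4$ on the part of $W$ in the shell. So $\chi$, set equal to $1$
on $\Omega_{3/4}$, is smooth on the compact set $X:=W\cap\Omega_{\Lambda+1}$. For
$\Lambda$ large $\Theta'\le C/\Lambda\le\e$, and $\chi\ge1-\e$ on $X\cap\Omega_4$.
Below $\Theta'$ and $\Theta''$ are evaluated at $r+k$.

With $e_0:=\partial_t/|\partial_t|$ decompose $V=V^0e_0+V^\perp$ orthogonally and
set
$$\varphi(V):=V^0-g(V^\perp,V^\perp)^{1/2},\qquad
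\psi(V):=V^0+g(V^\perp,V^\perp)^{1/2}.$$
Then $0\le\varphi\le|V|$ and $\psi-\varphi\le4\|V^x\|$. If $V$ is timelike and $Z$
is future causal with $g(Z,e_0)=-1$, then $\varphi\psi=|V|^2$ gives
\begin{equation}\label{phipsi}
\varphi(V)\le\frac{|V|^2}{-g(V,Z)}\le\psi(V).
\end{equation}
Finally let $Q:=\{0\le t\le T,\ 1/2\le r\le3\}$. Set $q:=0$ if $m<0$, and otherwise
$$q:=(1+\e)(n-2)r^{1-n}\big(\beta'+(m+1)\e\big)\mathbf 1_Q.$$

\begin{lemma}\label{pointwise}
For $R$ large all future causal vectors $V$ over $X$ satisfy
$$\Hess\chi(V,V)+\Ric(V,V)_-+\mathcal G(V)\le\kappa q\,\varphi(V)^2,$$
where $(\cdot)_-$ denotes the negative part and
$$\mathcal G(V):=\tfrac12\Theta''\,(dr(V)+k'V^t)^2
+c_*\Theta'\big(\|V^x\|^2+|k'|(V^t)^2+\kappa\mathbf 1_{\{r\ge3\}}(V^t)^2\big).$$
\end{lemma}

\begin{proof}
One has
$$-\Hess\chi=\Theta''(dr+k'dt)^2+\Theta'(\Hess r+k''dt^2+k'\Hess t).$$
On $X$ the functions satisfy $\Theta''\ge c_*\Theta'$, $k''\ge c_*|k'|$ and
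$|k'|\le1$, and on the shell $\Hess t=o(1)$. With \eqref{hessr} this bounds
$-\Hess\chi(V,V)$ from below by
$$\tfrac12\Theta''(dr(V)+k'V^t)^2+c_*\Theta'\big(\|V^x\|^2+|k'|(V^t)^2\big)
+\Theta'\frac{(n-2)\kappa}{r^{n-1}}\Big(\beta-m-\frac\e2\Big)(V^t)^2.$$
Note that $\Theta'\ge c_*$ for $r\ge3/2$. If $r\ge3$ or $m<0$ then
$\beta-m-\e/2\ge\e/2$, and the errors in \eqref{ric} are absorbed after decreasing
$c_*$. In the remaining case what is left over is at most
$$(n-2)\kappa r^{1-n}\big(\beta'+(m+1)\Theta'\big)(V^t)^2,$$
and the coefficient is at most $C_*\kappa\Theta'$. For $t\notin[0,T]$ one has
$|k'|\ge c_*$, so this is absorbed as well. For $t\in[0,T]$ use
$(V^t)^2\le(1+\e)\varphi^2+C_*\|V^x\|^2$ and $\Theta'\le\e$.
\end{proof}

\subsection{The transport problem}

Let $\tau(x,y)$ be the supremum of the lengths of future directed causal curves from
$x$ to $y$ in $\Omega_{\Lambda+2}$, and zero if there is none. For $x,y\in X$ with
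$\tau(x,y)>0$ a maximizer exists by the limit curve theorem. It stays in $X$, and is
therefore a geodesic. Indeed by \eqref{hessr} the function $r$ has no local maximum
with $r\ge3$ along a causal geodesic in the shell. If the maximum of $r$ on the
maximizer exceeded $\Lambda+1$, a short geodesic chord across the last maximum point
would be admissible and longer. As usual it follows that $\tau$ is continuous on
$X\times X$. Note also that the causal geodesics $[0,1]\to X$ have bounded
velocities, by global hyperbolicity.

The fluid occupies $D:=X\cap\{\chi\ge0\}$. Its source and sink are
\begin{align*}
E_0&:=\{\Lambda<r\le\Lambda+h,\ T/5\le t\le2T/5\},\\
E_1&:=\{\Lambda<r\le\Lambda+h',\ 3T/5\le t\le4T/5\},
\end{align*}
where $h'\le2h$ is determined by $\vol(E_0)=\vol(E_1)$. Take a coupling of
$\vol|_{D\cup E_0}$ and $\vol|_{D\cup E_1}$ which maximizes the integral of the
continuous function $\log\max\{\tau,\delta\}$. By Kantorovich duality
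\cite[Theorem 5.10]{villani} there are continuous functions $u_0,u_1$ on $X$ with
\begin{equation}\label{dual}
u_1(y)-u_0(x)\ge\log\max\{\tau(x,y),\delta\},
\end{equation}
and equality holds on the support of the coupling.

The mass of $\{\tau\le\delta\}$ tends to zero with $\delta$. For this it suffices to
find couplings which give arbitrarily small mass to $\{\tau=0\}$. Couple $E_0$ and
$E_1$ by the product, on which $\tau>0$ by \eqref{travel}. Move $D$ for a short time
along a future timelike vector field, and couple the small remainder arbitrarily.

Fix $\delta$ such that this mass is at most $h^3$, and discard this part of the
coupling. As in \cite{suhr} a Borel selection lifts the rest to a measure $\Pi$ on
affinely parameterized maximizers $\gamma\colon[0,1]\to X$. Its support is compact
and consists of curves with $|\dot\gamma|\ge\delta$. Let $\mu_s$ be the image of
$\Pi$ under $\gamma\mapsto\gamma(s)$.

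\begin{lemma}\label{small}
As $h\to0$ the measures $\mu_s$ converge weakly to $\vol|_D$, uniformly in $s$.
Further there is $\ell=\ell(h)>0$ with $\ell\to0$ such that $|\dot\gamma|\le\ell$
for all $\gamma\in\supp\Pi$ which meet $Q$.
\end{lemma}

\begin{proof}
The integrals of a temporal function against $\mu_0$ and $\mu_1$ differ by $O(h)$.
So the $\Pi$-integral of the length in an auxiliary Riemannian metric is $O(h)$.
This gives the first claim. By \eqref{dual} the end points of two curves in
$\supp\Pi$ satisfy
$$\tau(x,y)\tau(x',y')\ge\tau(x,y')\tau(x',y).$$
If the second claim failed, a sequence of curves in the supports would converge to a
timelike geodesic with an inner point $z\in\inte D$. By the length bound there are
other curves in the supports whose end points $x',y'$ both converge to $z$. Then the
left hand side tends to zero and the right hand side does not.
\end{proof}

For $0<s<1$ define the intermediate potentials
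\begin{align*}
u^-_s(z)&:=\max_{x\in X}\Big(u_0(x)+s\log\frac{\tau(x,z)}s\Big),\\
u^+_s(z)&:=\min_{y\in X}\Big(u_1(y)-(1-s)\log\frac{\tau(z,y)}{1-s}\Big).
\end{align*}
They are finite on $\inte X$. The function $u^-_s$ tends to $-\infty$ at the past
boundary of $W$, and $u^+_s$ tends to $+\infty$ at the future boundary. The reverse
triangle inequality, the concavity of $\log$ and \eqref{dual} give $u^-_s\le u^+_s$,
with equality on $\mathcal K_s:=\{\gamma(s)\,|\;\gamma\in\supp\Pi\}$.

\begin{lemma}\label{semiconvex}
On $\inte X$ the functions $u^-_s$ and $-u^+_s$ are locally semiconvex. At points of
twice differentiability set
$$f^\pm_s:=\sup\Big\{\Big(\frac{\pm\Hess u^\pm_s(Z,Z)}{du^\pm_s(Z)^2}\Big)_+\,\Big|\;
Z\ne0\text{ future causal}\Big\}.$$
Then $f^-_s=O(1/s)$ and $f^+_s=O(1/(1-s))$.
\end{lemma}

\begin{proof}
Let $x$ realize $u^-_s(z)$ and let $\zeta\colon[0,1]\to X$ be a maximizer from $x$
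to $z$, with velocity $V$. Extend $Z\in T_zM$ to a parallel field along $\zeta$. Set
$\zeta_Z(\lambda):=\exp_{\zeta(\lambda)}(\lambda Z)$ and
$\Psi(\exp Z):=\int_0^1\log|\dot\zeta_Z|\,d\lambda$. By Jensen's inequality
$u_0(x)+s(\Psi-\log s)$ touches $u^-_s$ from below at $z$. Locally in $z$ the length
$|V|$ is bounded below, so these functions have uniform $C^2$ bounds and uniformly
timelike gradients. This gives semiconvexity. The variation formulas read
\begin{align*}
d\Psi(Z)&=-\frac{g(V,Z)}{|V|^2},\\
\Hess\Psi(Z,Z)&=-2\,d\Psi(Z)^2-\frac{g(Z,Z)}{|V|^2}
+\int_0^1\lambda^2\,\frac{g(\mathrm{Rm}(Z,V)V,Z)}{|V|^2}\,d\lambda.
\end{align*}
Normalize a future causal $Z$ as $V/|V|+Z'$ with $Z'\perp V$ and $g(Z',Z')\le1$.
Then $d\Psi(Z)=1/|V|$, and it remains to bound $Z'\wedge V$. Take an orthonormal
frame whose timelike member $e_0$ belongs to a fixed vector field, such that
$V=|V|(\cosh b\;e_0+\sinh b\;e_1)$. Then
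$V\wedge(\sinh b\;e_0+\cosh b\;e_1)=|V|\,e_0\wedge e_1$ and the $V\wedge e_i$ are
$O(1)$, as required. The argument for $u^+_s$ is the time reverse.
\end{proof}

Let $\gamma$ be a future directed causal geodesic in $\inte X$ almost all of whose
points are points of twice differentiability. Set $\Phi^\pm:=1/(u^\pm_s\circ\gamma)'$.
By semiconvexity the singular part of $d\Phi^-$ is nonpositive and that of $d\Phi^+$
is nonnegative. So in the sense of measures
\begin{equation}\label{line}
d\Phi^-\le f^-_s\,d\lambda,\qquad d\Phi^+\ge-f^+_s\,d\lambda.
\end{equation}

Where a semiconvex function touches a semiconcave one from below, both are
differentiable, and the differential is locally Lipschitz on the contact set
\cite{fathi}. Hence $\dot\gamma(s)=V_s(\gamma(s))$ on $\supp\Pi$, with
$$V_s:=\nabla u^\pm_s/g(\nabla u^\pm_s,\nabla u^\pm_s)$$
Lipschitz on $\mathcal K_s$. This is the intermediate regularity of \cite{suhr} for
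the present cost. On $\mathcal K_s$ one has
\begin{equation}\label{contact}
1/du^\pm_s(Z)=-|V_s|^2/g(V_s,Z).
\end{equation}
At almost every point of $\mathcal K_s$ both potentials are twice differentiable and
have the same Hessian. There let $S_s$ be the symmetric matrix of
$|V_s|^2\Hess u^\pm_s$ in an orthonormal frame starting with $V_s/|V_s|$, and let
$|S_s|$ be its Euclidean norm. Differentiating the formula for $V_s$ shows that
$\nabla V_s$ has the matrix $-S_s$. Thus $\tr((\nabla V_s)^2)=|S_s|^2$. This
positivity is the ellipticity exploited in \cite{mccann,bgmos}.

A causal vector whose first component in this frame is $1$ has squared Euclidean
norm at most $2$. So $f^+_s$ is at most twice the positive part of the largest
eigenvalue of $S_s$, and $f^-_s$ is at most twice the negative part of the smallest
one. Therefore
\begin{equation}\label{eigen}
(f^-_s)^2+(f^+_s)^2\le4|S_s|^2.
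\end{equation}

Let $G(s,s'):=\min\{s,s'\}-ss'$ be the Green function of $[0,1]$ and set
$G(s):=G(1/2,s)$. Note that $G(s,s')\le2G(s')$. The next lemma is displacement
convexity with its remainder. The argument follows \cite{cms,mccann}, see also
\cite{os} for concave functions of the time separation.

\begin{lemma}\label{jacobi}
For $0<s<1$ one has $\mu_s=\eta_s\vol$, and for $\Pi$-almost every $\gamma$
$$\log\eta_s(\gamma(s))+\int_0^1G(s,s')\big(|S_{s'}|^2+\Ric(\dot\gamma,\dot\gamma)\big)
(\gamma(s'))\,ds'\le0.$$
\end{lemma}

\begin{proof}
The maps $\Upsilon_{s'}(z):=\exp_z((s'-s)V_s(z))$ send $\gamma(s)$ to $\gamma(s')$.
They are Lipschitz on $\mathcal K_s$, and bi-Lipschitz for $0<s'<1$. Almost
everywhere on $\mathcal K_s$ their differentials are Jacobi fields in $s'$, whose
determinant $\mathcal J(s')$ is therefore positive on $(0,1)$. For Borel sets
$E\subset\mathcal K_s$ and $i=0,1$ one has
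$$\mu_s(E)\le\mu_i(\Upsilon_iE)\le\vol(\Upsilon_iE)\le\int_E\mathcal J(i)\,d\vol.$$
So $\mu_s$ has a density $\eta_s\le\min\{\mathcal J(0),\mathcal J(1)\}$.
Differentiating $\partial_{s'}\Upsilon_{s'}=V_{s'}\circ\Upsilon_{s'}$ identifies the
logarithmic derivative of the Jacobi fields with $\nabla V_{s'}$ for almost every
$(\gamma,s')$. The Riccati equation gives
$(\log\mathcal J)''=-|S_{s'}|^2-\Ric(\dot\gamma,\dot\gamma)$. Since
$\mathcal J(s)=1$ the claim follows.
\end{proof}

Set $H(\eta):=\eta\log\eta-\eta+1\ge0$ and
$$\mathcal C:=\kappa\iint G(s)\,q\,\varphi(\dot\gamma(s))^2\,ds\,d\Pi.$$

\begin{prop}\label{upper}
One has $\mathcal C>0$, and in particular $m\ge0$. Further
\begin{gather}
\iint G(s)\Big(\chi_+(\gamma(\tfrac12))\,|S_s|^2(\gamma(s))
+\tfrac12\mathcal G(\dot\gamma(s))\Big)\,ds\,d\Pi\le\mathcal C,\label{up1}\\
\int_D\chi H(\eta_s)\,d\vol\le3\,\mathcal C\quad\text{for all }0<s<1.\label{up2}
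\end{gather}
\end{prop}

\begin{proof}
On $E_0$ and $E_1$ one has $|\chi|\le Ch/\Lambda$. So for $i=0,1$
$$\int\chi\,d\mu_i\ge\int_D\chi\,d\vol-\mathcal E,\qquad
\mathcal E:=Ch^2T\Lambda^{n-2}.$$
Green's formula for $\chi\circ\gamma$ gives
$$\int_D\chi(1-\eta_s)\,d\vol\le\int_D\chi\,d\vol-\int\chi\,d\mu_s
\le\mathcal E+\iint G(s,s')\Hess\chi(\dot\gamma,\dot\gamma)\,ds'\,d\Pi.$$
Multiply the inequality of Lemma \ref{jacobi} by $\chi_+(\gamma(s))\le1$, integrate,
and add. With Lemma \ref{pointwise} one obtains
\begin{equation}\label{entropy}
\begin{split}
\int_D\chi H(\eta_s)\,d\vol
+\iint G(s,s')\big(\chi_+(\gamma(s))&|S_{s'}|^2+\mathcal G\big)\,ds'\,d\Pi\\
&\le\mathcal E+\kappa\iint G(s,s')\,q\varphi^2\,ds'\,d\Pi.
\end{split}
\end{equation}
It suffices to show that $\mathcal Y:=\iint G(s)\mathcal G\,ds\,d\Pi\ge2\mathcal E$.
Then \eqref{entropy} with $s=1/2$ gives \eqref{up1} and $\mathcal C\ge\mathcal E>0$,
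and \eqref{up2} follows from \eqref{entropy} for general $s$.

The reason for this bound is that mass has to travel from $E_0$ to $E_1$. Let
$\xi:=\xi_1(r)\xi_2(t/T)$ with fixed smooth functions of modulus at most one. Here
$\xi_1=0$ for $r\le4$ and $\xi_1=1$ for $r\ge5$. The function $\xi_2$ is supported
in $(0,1)$ and equals $-1$ on $[1/5,2/5]$ and $1$ on $[3/5,4/5]$. Then
$$\int\xi\,d(\mu_1-\mu_0)\ge chT\Lambda^{n-1}.$$
Since $|\int_0^s(1-8G)|\le2G(s)$, integration by parts gives for $f=\xi\circ\gamma$
$$f(1)-f(0)\le8\int_0^1G|f'|\,ds+2\int_0^1G|f''|\,ds.$$
On $X\cap\supp\xi$ one has $k=0$ and $\mathcal G\ge c_*\kappa(V^t)^2$, so
$f''=O(\mathcal G)$. Moreover
$$|f'|\le C|dr(V)|\mathbf 1_{\{4\le r\le5\}}+CV^t/T$$
there, and $\mathcal G\ge c\,dr(V)^2/\Lambda$ for $4\le r\le5$. The Cauchy--Schwarz
inequality and Lemma \ref{small} yield
$$chT\Lambda^{n-1}\le C(\Lambda T\mathcal Y)^{1/2}
+C_*\Big(\frac{\mathcal Y}{\kappa T}\Big)^{1/2}+O(\mathcal Y).$$
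For $T$ large and then $h$ small this implies $\mathcal Y\ge ch^2T\Lambda^{2n-3}$.
This is at least $2\mathcal E$ if $\Lambda$ has been chosen large.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

It remains to show $a^{n-2}\le2m$. One selects a time interval on which the estimate
of Proposition \ref{upper} holds and the velocity is almost constant, and compares
with Proposition \ref{modulus}.

(1) Call $z\in X\cap\Omega_4$ {\it regular} at time $s$ if $z=\gamma(s)$ with
$\gamma\in\supp\Pi$, the matrix $S_s(z)$ is defined, $|\eta_s(z)-1|\le\e$ and
$\chi(\gamma(1/2))\ge1-2\e$. Let $\mathcal R_s$ be the set of regular points and
$\mathcal N_s:=X\cap\Omega_4\setminus\mathcal R_s$. Then
\begin{equation}\label{irregular}
\vol(\mathcal N_s)+\mu_s(\mathcal N_s)=O(\mathcal C)
\end{equation}
uniformly in $s$. For the points with $|\eta_s-1|>\e$ this follows from
\eqref{up2}. If the last condition fails, $\chi\circ\gamma$ varies by at least $\e$.
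Its second derivative is $O(1)$ and $d\chi(V)^2=O(\mathcal G(V))$. So
$\int G\,\mathcal G(\dot\gamma)\,ds$ is bounded below independently of $h$, and by
\eqref{up1} these curves have mass $O(\mathcal C)$. Note that
$\mathcal C=O(\ell^2)$ by Lemma \ref{small}.

Set $\varphi_s:=\varphi(V_s)$ and $\psi_s:=\psi(V_s)$ on $Q\cap\mathcal R_s$, and
zero elsewhere. Then $\varphi_s\le\ell$. Define
$$F^\pm_s:=(f^\pm_s)^2\,\mathbf 1_{\mathcal R_s}
+\ell^{1/2}f^\pm_s\,\mathbf 1_{\mathcal N_s},\qquad
\mathcal I:=\kappa\int_0^1G(s)\int q\varphi_s^2\,d\vol\,ds.$$
By \eqref{irregular} one has $\mathcal C\le(1+\e)\mathcal I+O(\ell^2\mathcal C)$,
hence $0<\mathcal C\le(1+2\e)\mathcal I$. On $\mathcal R_s$ use \eqref{eigen} and
\eqref{up1}. On $\mathcal N_s$ use \eqref{irregular} and $G(s)f^\pm_s=O(1)$. For $h$
small this gives
\begin{gather*}
\int_0^1G(s)\int(F^-_s+F^+_s)\,d\vol\,ds\le(4+C\e)\mathcal I,\\
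\int_0^1G(s)\int_{\{r\ge3/2\}}(\psi_s-\varphi_s)^2\,d\vol\,ds\le C_*\mathcal I.
\end{gather*}
Let $Q_i'\subset Q_i\subset Q_i''$ be the parts of $\{t\in I_i\}$ with $r$ in
$[3/2,3]$, $[1/2,3]$ and $[1/4,4]$ respectively. Averaging over $s$ and $i$, one
finds a pair $(s,i)$ with
\begin{equation}\label{window}
\begin{split}
\int_{\mathcal S^-_i}F^-_s+\int_{\mathcal S^+_i}F^+_s
+\e\int_{Q_i''}(F^-_s+F^+_s)&+c_*\int_{Q_i'}(\psi_s-\varphi_s)^2\\
&<(4+C\e)\kappa\,e,\qquad e:=\int_{Q_i}q\varphi_s^2.
\end{split}
\end{equation}
In particular $e>0$. Fix this pair and drop the index $s$.

(2) There is a constant $v\ge0$ with
\begin{equation}\label{constant}
\int_{Q_i'}(\varphi-v)^2+\int_{Q_i}(\varphi-v)_+^2=o(e).
\end{equation}
Here $h$ is taken so small, depending on $R$ and $T$, that $\vol(\mathcal N)=o(1)$.

Every point of $Q_i$ is joined in $Q_i$ to an inner point of $Q_i'$ by a radial
timelike geodesic of $g_0$, and such a geodesic has no conjugate points. Let
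$B\subset Q_i$ and $B'\subset Q_i'$ be small relatively open neighborhoods of its
ends. Since $g$ is $C^2$-close to $g_0$, the pairs $(z,z')\in B\times B'$ are joined
by a smooth family of timelike geodesics in $Q_i''$. Along them $g(\dot\gamma,e_0)$
is constant up to a factor $1+o(1)$. Changing variables in $z$ on one half of the
geodesic and in $z'$ on the other, one gets
$$\int_{B\times B'}\int F\,d\lambda\le C_*\int_{Q_i''}F\quad\text{for all }F\ge0.$$
For almost all pairs of regular points \eqref{phipsi}, \eqref{line} and
\eqref{contact} give, in either time order,
$$\varphi(z)\le(1+o(1))\psi(z')+C_*\int(f^-+f^+)\,d\lambda.$$
Now use $\varphi\le\ell$ and
\begin{equation}\label{elementary}
\min\{\ell,x+y\}^2\le x^2+2\ell y\qquad(x,y\ge0),
\end{equation}
where $x$ and $y$ are the contributions of $\mathcal R$ and $\mathcal N$ to the
integral. It follows that
$$\big(\varphi(z)-(1+o(1))\psi(z')\big)_+^2\le C_*\int(F^-+F^+)\,d\lambda.$$
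One has $\int_{Q_i}\varphi^2\le C_*e$. So \eqref{window}, $\kappa=o(1)$ and
$\vol(\mathcal N)=o(1)$ imply
$$\int_{B\times B'}\big(\varphi(z)-\varphi(z')\big)_+^2=o(e).$$
The same holds with the roles of $B'$ and $B\cap Q_i'$ exchanged. Hence on
$B\cap Q_i'$ the function $\varphi$ is within $o(e^{1/2})$ of a constant in $L^2$.
Finitely many sets $B$ cover $Q_i$, and up to translation in $t$ they can be chosen
independently of $R$ and $i$. Since $Q_i'$ is connected, \eqref{constant} follows.

(3) For $R$ large \eqref{constant} and the definition of $q$ give
\begin{equation}\label{energy}
e\le(1+\e)v^2\int_{Q_i}q\le(n-2)(m+C\e)L|N|\,v^2.
\end{equation}
In particular $v>0$. By \eqref{constant} and Chebyshev's inequality there is
$\rho\in[3/2,2]$ such that $\varphi\ge(1-\e)v$ on a set
$E\subset\T_\rho\cap Q_i$ of $dt\,d\omega$-measure at least $(1-\e)L|N|$. The points
of $E$ are regular.

Consider a ray of an outgoing bundle which ends in $E$. By Fubini's theorem
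\eqref{line} holds on the part in $\inte W$ of almost every such ray. Where the ray
enters $\inte W$ the potential $u^-$ tends to $-\infty$ at a finite affine
parameter. So $\liminf\Phi^-=0$ there. At the end $\Phi^-\ge v':=(1-2\e)v$ by
\eqref{phipsi} and \eqref{contact}. Hence $\int f^-d\lambda\ge v'$, and also
$v'\le\ell$. By \eqref{elementary} Proposition \ref{modulus} applies to
$$f_1=f^-\mathbf 1_{\mathcal R}/v',\qquad
f_2=2\ell f^-\mathbf 1_{\mathcal N}/v'^2.$$
For $h$ small $2CR\ell\le\ell^{1/2}$. The same argument applies to ingoing bundles
and $u^+$. Thus for both signs
$$\int_{\mathcal S^\pm_i}F^\pm\ge(1-C\e)(n-2)\kappa a^{n-2}L|N|\,v^2.$$
Inserting this and \eqref{energy} into \eqref{window} one arrives at
$$2(1-C\e)\,a^{n-2}\le(4+C\e)(m+C\e).$$
As $\e\to0$ this gives $a^{n-2}\le2m$. Since $a$ was any positive number with
$|N|a^{n-1}<A(\Sigma)$, the theorem follows.\qed

\end{document}
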